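\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\M}{\mathcal{M}}

\title[Bochner--Riesz estimates in higher codimension]{Sharp Bochner--Riesz estimates for Veronese manifolds and free submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bochner--Riesz problem for a submanifold $S$ asks when the localized multiplier $\dist(\cdot,S)^\alpha$ is bounded on $L^p$. We solve it for the quadratic Veronese manifold in every dimension $d$. For $p\geq2$ and $\alpha>0$ not an even integer, boundedness holds if and only if $\alpha>\max_{0\le k\le d}k(p-k-3)/(2p)$. The critical index therefore has $d$ corners, at $p=4,6,\dots,2d+2$. The same condition is sufficient for every smooth submanifold whose second fundamental form is injective. We also show that the Carleson--Sj\"olin interval $[4/3,4]$ is the exact range of boundedness for all positive orders whenever the second fundamental form is a nonsingular bilinear map. The proof is a broad--narrow analysis in which a rank computation for the broad part exactly matches a decoupling exponent for the narrow part.
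\end{abstract}

\maketitle

\section{Introduction}

Let $d,n\geq1$, $N=d+n$, and let $S\subset\R^N$ be a smooth embedded submanifold of dimension $d$. Fix $\chi\in C_c^\infty(\R^N)$, not identically zero on $S$, and supported in a tubular neighborhood in which the nearest point projection to $S$ is smooth. For $\alpha>0$ put
$$m^\alpha(z):=\chi(z)\dist(z,S)^\alpha .$$
Let $\M_p$ be the space of Fourier multipliers on $L^p$. The Bochner--Riesz problem for $S$ is to find all $p$ and $\alpha$ such that
\begin{equation}\label{aim}
m^\alpha\in\M_p .
\end{equation}
By duality it is enough to consider $2\le p\le\infty$. If $\alpha$ is an even integer, then $m^\alpha$ is smooth, so these values are excluded from all necessary conditions.

When $S$ is a sphere, the Bochner--Riesz conjecture predicts \eqref{aim} for
\begin{equation}\label{herz}
\alpha>\max\Big\{0,\frac d2-\frac Np\Big\}.
\end{equation}
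The second term expresses that the convolution kernel lies in $L^{p'}$. Carleson--Sj\"olin \cite{CS} proved the conjecture in the plane, and Fefferman \cite{Fef} gave another proof. In higher dimensions, progress has followed that on Fourier restriction; see for instance \cite{Fef,BG,Lee}. A proof for $N=3$ was recently announced in \cite{OAI}. We do not use it.

For $n\geq2$ the problem was studied by Mockenhaupt \cite{Moc} and Wheeler \cite{Whe1,Whe2}. They obtained bounds that are sharp in $\alpha$ at exponents $p$ for which an $L^2\to L^p$ extension estimate holds. Wheeler also found varieties for which integrability of the kernel does not govern \eqref{aim}. At $p=4$, square function estimates of C\'ordoba--Fefferman type are known for the complex parabola and some other quadratic manifolds; see \cite{Sch} and the references there.

The basic higher codimensional analogue of the parabola is the Veronese manifold
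$$\mathcal V_d:=\{(\xi,\xi\xi^T):\xi\in\R^d\}\subset\R^d\times\Sym_d\cong\R^{d(d+3)/2},$$
where $\Sym_d$ is the space of real symmetric $d\times d$ matrices. The analogue of the circle is the standard embedding of real projective space,
$$\mathcal P_d:=\{vv^T:v\in\R^{d+1},\ |v|=1\}\subset\{X\in\Sym_{d+1}:\operatorname{tr}X=1\}\cong\R^{d(d+3)/2}.$$
The restriction theory of $\mathcal V_d$ is complete \cite{Moc,BL,Obe}. However, its $L^2\to L^p$ extension estimate requires $p\geq2d+4$, so the method above stops there. To our knowledge, for $d\geq2$ the critical Bochner--Riesz index was not known at any $4<p<2d+4$.

In this paper we determine it for all $d$ and $p$. We first introduce the relevant curvature condition. Write $v\odot w=\frac12(vw^T+wv^T)$. For a subspace $V\subset\R^d$, let $V\odot\R^d$ be the span of all $v\odot w$ with $v\in V$ and $w\in\R^d$. If $\dim V=j$, this space has dimension
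$$r_j:=dj-\frac{j(j-1)}2 .$$
A symmetric bilinear map $B:\R^d\times\R^d\to\R^n$ can be viewed as a linear map on $\Sym_d$. For $1\le j\le d$, we call $B$ \emph{$j$-free} if it is injective on $V\odot\R^d$ for every $j$-dimensional $V$. We call $S$ $j$-free if its second fundamental form is $j$-free at every point. For the graph of a map $\phi$, this means that each $D^2\phi(\xi)$ is $j$-free. The $d$-free submanifolds are the \emph{free} submanifolds of isometric embedding theory, and they include $\mathcal V_d$ and $\mathcal P_d$. Finally, set
$$\alpha_d(p):=\max_{0\le k\le d}\frac{k(p-k-3)}{2p},\qquad \alpha_d(\infty):=\frac d2 .$$

\begin{theorem}\label{main}
Let $S\subset\R^N$ be a free submanifold of dimension $d\geq1$, and let $2\le p\le\infty$. Then \eqref{aim} holds whenever
\begin{equation}\label{cond}
\alpha>\alpha_d(p).
\end{equation}
Conversely, if $\alpha>0$ is not an even integer, then \eqref{cond} is necessary in each of the following cases.

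\noindent{\rm(1)} $S=\mathcal V_d$ or $S=\mathcal P_d$, and $p$ is arbitrary.

\noindent{\rm(2)} $S$ is any free submanifold of $\R^{d(d+3)/2}$, and $p\geq2d+2$.
\end{theorem}

\begin{remark}
For $k<d$, the $k$th term in $\alpha_d(p)$ is the largest when $2k+2\le p\le2k+4$. The last term equals $\frac d2-\frac{d(d+3)}{2p}$ and is the largest when $p\geq2d+2$. So for the Veronese manifolds, \eqref{herz} is the correct condition exactly when $p\le4$ or $p\geq2d+2$. The case $d=1$ is the Carleson--Sj\"olin theorem. For the Veronese surface in $\R^5$, the critical index is $\max\{0,\frac12-\frac2p,1-\frac5p\}$.
\end{remark}

The sufficiency in Theorem \ref{main} is the case $j=d$ of the next result, which has further sharp consequences (see Section \ref{s5}).

\begin{theorem}\label{general}
Let $S$ be $j$-free for some $1\le j\le d$. Then \eqref{aim} holds if $2\le p\le2j+2$ and $\alpha>\alpha_d(p)$. It also holds if $2j+2\le p\le\infty$ and $\alpha>\frac d2-\frac{d+r_j}p$.
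\end{theorem}

Let us explain the proof. Write $S$ locally as the graph of $\phi$, and consider the evolution $U_t=e^{2\pi it\cdot\phi(D)}$, whose time variable $t$ lies in $\R^n$. At the corner $p=2j+2$ we must show, for $f$ with bounded frequencies, that
\begin{equation}\label{heur}
R^{-n}\int_{|t|\le R}\|U_tf\|_p^p\,\dd t\lesssim_\epsilon R^{\frac{j(j-1)}2+\epsilon}\|f\|_p^p .
\end{equation}
Divide the frequencies into cubes of side $K^{-1}$, and suppose first that $j+1$ affinely independent cubes contribute. The map $(\xi_0,\dots,\xi_j)\mapsto\sum\phi(\xi_i)$, with $\sum\xi_i$ fixed, then has rank at least $r_j$. This gives a multilinear $L^2$ estimate with a gain of $R^{-r_j}$. Passing from $L^2$ to $L^p$ on spatial cubes of side $R$ costs $R^{dj}$, and $dj-r_j=j(j-1)/2$.

Otherwise the contributing cubes lie near a $(j-1)$-plane, and that part of $S$ projects onto a neighborhood of $\mathcal V_{j-1}$. Decoupling for $\mathcal V_{j-1}$ costs $K^{j(j-1)}$, which is exactly what \eqref{heur} recovers when $R$ is replaced by $R/K^2$. The two cases thus balance at every corner.

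The broad--narrow analysis is due to Bourgain--Guth \cite{BG}. It was combined with lower dimensional decoupling to prove restriction estimates for quadratic manifolds in \cite{GOZZ,GGO}. The passage from $L^2$ estimates to multiplier bounds by spatial localization goes back to Fefferman and Stein \cite{Fef}, and a multilinear version appears in \cite{Lee}. We measure transversality by a minor of the Jacobian of the sum map, with the remaining variables frozen. This device is used in the bilinear estimates of Guo--Oh \cite{GO} and Cao--Miao--Pang \cite[Theorem 3.1]{CMP}. The only deep result that we use is the decoupling theorem of Guo--Zhang \cite{GZ}.

\vskip0.3cm
\noindent\textbf{Outline of the paper.} Section \ref{s2} contains the linear algebra. Section \ref{s3} proves \eqref{heur}. In Section \ref{s4} we deduce Theorems \ref{main} and \ref{general}. Section \ref{s5} gives applications and describes what remains open.

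\vskip0.3cm
\noindent\textbf{Notation.} We write $e(b)=e^{2\pi ib}$, and $m(D)$ for the operator with multiplier $m$. The orthogonal projection onto $V$ is $\pi_V$, and $\Sym(V)$ is the span of all $v\odot w$ with $v,w\in V$. In Sections \ref{s2} and \ref{s3}, implicit constants may depend on $d$, $n$ and the fixed map $B$. Any other dependence is shown by a subscript.

\section{Properties of $j$-free maps}\label{s2}

Fix $1\le j\le d$ and a $j$-free map $B$, and put $Q(\xi)=B(\xi,\xi)$. Note that $B$ is also $i$-free for $i\le j$. By compactness of the Grassmannians,
\begin{equation}\label{lower}
|B(X)|\gtrsim|X|\qquad\text{for all }X\in V\odot\R^d,\quad\dim V\le j .
\end{equation}
The first lemma is used for the broad part and the second for the narrow part. The third separates the two cases.

\begin{lemma}\label{rank}
For each $K\geq1$ there is $c_K>0$ with the following property. Suppose that $|h_1|,\dots,|h_j|\le4\sqrt d$ and that the $d\times j$ matrix $(h_1,\dots,h_j)$ has least singular value at least $K^{-1}$. Then the linear map
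$$\R^{dj}\ni(w_1,\dots,w_j)\mapsto\sum_{i=1}^jB(h_i,w_i)\in\R^n$$
has an $r_j\times r_j$ minor of absolute value at least $c_K$.
\end{lemma}

\begin{proof}
The span $V$ of the $h_i$ has dimension $j$. The range of the map is $B(V\odot\R^d)$, which has dimension $r_j$. So the largest absolute value of such a minor is a positive continuous function on a compact set of tuples.
\end{proof}

\begin{lemma}\label{proj}
If $\dim V\le j$, there is a linear surjection $L_V:\R^n\to\Sym(V)$ with $\|L_V\|\lesssim1$ and
$$L_VB(v,w)=v\odot\pi_Vw\qquad\text{for all }v\in V,\ w\in\R^d .$$
\end{lemma}

\begin{proof}
Project orthogonally onto $B(V\odot\R^d)$, invert $B$ there using \eqref{lower}, and apply $X\mapsto\pi_VX\pi_V$.
\end{proof}

We say that $c_0,\dots,c_j\in\R^d$ are \emph{$K$-transverse} if, for all $\xi_i\in c_i+[-2/K,2/K]^d$, the matrix $(\xi_1-\xi_0,\dots,\xi_j-\xi_0)$ has least singular value at least $K^{-1}$.

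\begin{lemma}\label{greedy}
There is $C_0=C_0(d)$ such that every nonempty finite set $\mathcal E\subset\R^d$ either contains a $K$-transverse tuple or lies within $C_0/K$ of an affine subspace of dimension $j-1$.
\end{lemma}

\begin{proof}
Choose any $c_0\in\mathcal E$. For $1\le i\le j$, choose $c_i\in\mathcal E$ at maximal distance $\delta_i$ from the affine span of $c_0,\dots,c_{i-1}$. If $\delta_j\le C_0/K$, the second alternative holds.

Otherwise $\delta_1\geq\dots\geq\delta_j>C_0/K$. Let $e_1,\dots,e_j$ be the Gram--Schmidt basis obtained from the vectors $c_l-c_0$. The number $\langle c_l-c_0,e_i\rangle$ is zero for $i>l$ and equals $\delta_i$ for $i=l$. For $i<l$ its absolute value is at most $\delta_i$, by maximality. So the matrix of these numbers is $\operatorname{diag}(\delta_i)$ times a unipotent triangular matrix with entries in $[-1,1]$. Its least singular value is therefore at least $c(d)\delta_j$. Moving each point by $O(1/K)$ changes the singular values by $O(1/K)$. Thus the tuple is $K$-transverse if $C_0$ is large.
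\end{proof}

\section{Broad--narrow analysis and induction on scale}\label{s3}

Throughout this section,
$$p=2j+2,\qquad\beta=\frac{j(j-1)}2=dj-r_j,\qquad M=(d+1)^2 .$$
For $0<\sigma\le1$, let $\Phi_\sigma$ be the class of smooth maps $\phi:[-4,4]^d\to\R^n$ such that
$$\phi(0)=0,\qquad\nabla\phi(0)=0,\qquad|\partial^\gamma(\phi-Q)|\le\sigma\quad\text{for }2\le|\gamma|\le M+2 .$$
For $\phi\in\Phi_\sigma$, $t\in\R^n$ and $\supp\widehat f\subset[-2,2]^d$, define
$$U_tf(x)=U_t^\phi f(x):=\int e\big(x\cdot\xi+t\cdot\phi(\xi)\big)\widehat f(\xi)\,\dd\xi .$$
Let $\rho\in C_c^\infty((-4,4)^d)$, and let $\kappa_t$ be the inverse Fourier transform of $\rho\,e(t\cdot\phi)$. Plancherel's theorem and integration by parts give
\begin{equation}\label{kernel}
\|\kappa_t\|_2\lesssim_\rho1,\qquad|\kappa_t(y)|\lesssim_\rho|y|^{-M}\quad\text{for }|y|\geq C_1(1+|t|),
\end{equation}
for some $C_1\geq1$ depending only on $B$. Hence $\|\kappa_t\|_1\lesssim_\rho(1+|t|)^{d/2}$. Taking $\rho=1$ on $[-2,2]^d$, we obtain
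\begin{equation}\label{fixed}
\|U_tf\|_q\lesssim(1+|t|)^{d/2}\|f\|_q,\qquad1\le q\le\infty .
\end{equation}

For $R\geq1$ put $\omega_R(t):=R^{-n}(1+|t|/R)^{-n-dp}$. Let $A(R)=A_\sigma(R)$ be the least constant such that
$$\int_{\R^n}\|U_t^\phi f\|_p^p\,\omega_R(t)\,\dd t\le A(R)\|f\|_p^p$$
for all $\phi\in\Phi_\sigma$ and all Schwartz functions $f$ with $\supp\widehat f\subset[-1,1]^d$. By \eqref{fixed}, $A(R)\lesssim R^{dp/2}$. The main result of this section is the following.

\begin{theorem}\label{smoothing}
For every $\epsilon>0$ there is $\sigma>0$ such that $A_\sigma(R)\lesssim_\epsilon R^{\beta+\epsilon}$ for all $R\geq1$.
\end{theorem}

Let $K\geq2$ be an integer. For $\nu\in\mathbb Z^d\cap[-K,K]^d$, put
$$c_\nu=\nu/K,\qquad\tau_\nu=c_\nu+[-1/K,1/K]^d,\qquad\tau_\nu^*=c_\nu+[-2/K,2/K]^d .$$
We call $(\nu_0,\dots,\nu_j)$ transverse if $c_{\nu_0},\dots,c_{\nu_j}$ are $K$-transverse.

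\subsection{A multilinear estimate}

\begin{proposition}\label{broad}
There is $\sigma(K)>0$ such that the following holds for $\sigma\le\sigma(K)$ and $\phi\in\Phi_\sigma$. If $(\nu_0,\dots,\nu_j)$ is transverse and the $g_i$ are Schwartz functions with $\supp\widehat g_i\subset\tau_{\nu_i}$, then for $R\geq1$,
$$\iint\prod_{i=0}^j|U_tg_i(x)|^2\,\omega_R(t)\,\dd x\,\dd t\lesssim_KR^\beta\prod_{i=0}^j\|g_i\|_p^2 .$$
\end{proposition}

\begin{proof}
\emph{Step 1.} We first show that if $G_i\in L^2$ and $\supp\widehat G_i\subset\tau_{\nu_i}^*$, then
\begin{equation}\label{L2}
R^{-n}\int_{|t|\le R}\int\prod_{i=0}^j|U_tG_i|^2\,\dd x\,\dd t\lesssim_KR^{-r_j}\prod_{i=0}^j\|G_i\|_2^2 .
\end{equation}
Fix $u\in\R^d$. For $\Xi=(\xi_1,\dots,\xi_j)$, put $\xi_0=u-\xi_1-\dots-\xi_j$. Let $\Omega_u$ be the convex set of those $\Xi$ with $\xi_i\in\tau^*_{\nu_i}$ for all $0\le i\le j$. On $\Omega_u$ define $\Psi_u(\Xi)=\sum_{i=0}^j\phi(\xi_i)$. Then
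$$D\Psi_u(\Xi)w=\sum_{i=1}^j\big(\nabla\phi(\xi_i)-\nabla\phi(\xi_0)\big)w_i=2\sum_{i=1}^jB(\xi_i-\xi_0,w_i)+O(\sigma|w|).$$
By Lemma \ref{rank}, if $\sigma(K)$ is small, then at each point some $r_j\times r_j$ minor of $D\Psi_u$ has absolute value at least $c_K$.

The second derivatives of $\Psi_u$ are $O(1)$. Intersecting $\Omega_u$ with small cubes, we therefore obtain $O_K(1)$ convex pieces with the following property. On each piece, a fixed $r_j\times r_j$ submatrix $J$ of $D\Psi_u$ satisfies $\|J-J_0\|\le\frac12\|J_0^{-1}\|^{-1}$, where $J_0$ is constant and $\|J_0^{-1}\|\lesssim_K1$. Freeze the $dj-r_j$ variables that do not correspond to columns of $J$. Each resulting slice is convex, so $|\Psi_u(\Xi)-\Psi_u(\Xi')|\gtrsim_K|\Xi-\Xi'|$ on it. By Fubini's theorem,
\begin{equation}\label{sublevel}
\big|\{\Xi\in\Omega_u:|\Psi_u(\Xi)-\eta|\le R^{-1}\}\big|\lesssim_KR^{-r_j}
\end{equation}
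uniformly in $u$ and $\eta\in\R^n$.

The Fourier transform in $x$ of $\prod_iU_tG_i$, evaluated at $u$, is $\int_{\Omega_u}e(t\cdot\Psi_u)H_u$, where $H_u(\Xi)=\prod_{i=0}^j\widehat G_i(\xi_i)$. Take a Schwartz function $\lambda\geq0$ on $\R^n$ with $\lambda\geq1$ on the unit ball and $\widehat\lambda$ supported in the unit ball. By \eqref{sublevel} and Schur's test,
\begin{align*}
R^{-n}\int\lambda(t/R)\Big|\int_{\Omega_u}e(t\cdot\Psi_u)H_u\Big|^2\dd t
&=\iint\widehat\lambda\big(R(\Psi_u(\Xi')-\Psi_u(\Xi))\big)H_u(\Xi)\overline{H_u(\Xi')}\,\dd\Xi\,\dd\Xi'\\
&\lesssim_KR^{-r_j}\int_{\Omega_u}|H_u|^2 .
\end{align*}
Integrating in $u$ and using Plancherel's theorem gives \eqref{L2}.

\emph{Step 2.} Next we prove
\begin{equation}\label{Lp}
R^{-n}\int_{|t|\le R}\int\prod_{i=0}^j|U_tg_i|^2\,\dd x\,\dd t\lesssim_KR^{\beta}\prod_{i=0}^j\|g_i\|_p^2 .
\end{equation}
Choose a smooth $\rho_i$ equal to $1$ on $\tau_{\nu_i}$ and supported in $\tau_{\nu_i}^*$. Tile $\R^d$ by cubes $\Delta$ of side $R$, and let $\Delta^*$ be the $2C_1R$-neighborhood of $\Delta$. For $x\in\Delta$ and $|t|\le R$, write
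$$U_tg_i(x)=a_i(x,t)+b_i(x,t),\qquad a_i(x,t):=U_t\rho_i(D)(g_i1_{\Delta^*})(x).$$
By \eqref{kernel}, $|b_i(\cdot,t)|\lesssim_K|g_i|*(|y|^{-M}1_{|y|\geq R})$. Together with \eqref{fixed}, this gives
$$\|b_i(\cdot,t)\|_p\lesssim_KR^{d-M}\|g_i\|_p,\qquad\|a_i(\cdot,t)\|_p\lesssim_KR^{d/2}\|g_i\|_p .$$
Expand $\prod_i(a_i+b_i)$. By H\"older's inequality, each term containing some $b_i$ contributes at most $C_KR^{2(d-M)+dj}\prod_i\|g_i\|_p^2$ to \eqref{Lp}. The exponent of $R$ here is negative.

For the term $\prod_ia_i$, apply \eqref{L2} for each $\Delta$. Since $(j+1)(1-2/p)=j$, H\"older's inequality bounds its contribution by a constant times
$$R^{-r_j}\sum_\Delta\prod_{i=0}^j\|g_i\|_{L^2(\Delta^*)}^2\lesssim R^{dj-r_j}\sum_\Delta\prod_{i=0}^j\|g_i\|_{L^p(\Delta^*)}^2\lesssim R^\beta\prod_{i=0}^j\|g_i\|_p^2 .$$
This proves \eqref{Lp}. Finally, $\omega_R\lesssim\sum_{l\geq0}2^{-ldp}(2^lR)^{-n}1_{|t|\le2^lR}$ and $dp>\beta$. The proposition follows by applying \eqref{Lp} at each scale $2^lR$.
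\end{proof}

\subsection{Decoupling}

We use the quadratic case of the theorem of Guo--Zhang \cite{GZ}. It is also contained in \cite[Theorem 1.1]{GOZZ}, which is formulated in terms of Fourier supports.

\begin{lemma}[\cite{GZ,GOZZ}]\label{dec}
Let $k\geq1$, $2\le q<\infty$, $C\geq1$ and $0<\delta<1$. Let $\{v_\nu\}$ be a family of points of $\R^k$ with $|v_\nu|\le C$, at most $C$ of which lie in any ball of radius $\delta$. Suppose that $H_\nu$ is a Schwartz function on $\R^k\times\Sym_k$ with Fourier support in the $C\delta^2$-neighborhood of $\{(v,vv^T):|v-v_\nu|\le C\delta\}$. Then
$$\Big\|\sum_\nu H_\nu\Big\|_q^q\lesssim_{k,q,C,\epsilon}\delta^{-\Gamma-\epsilon}\sum_\nu\|H_\nu\|_q^q,\qquad\Gamma=\max\Big\{\frac{k(q-2)}2,\ \max_{1\le l\le k}l(q-l-3)\Big\}.$$
\end{lemma}

The cited results are stated for a partition of $[0,1]^k$ into dyadic cubes. To obtain the form above, apply an affine symmetry of $\mathcal V_k$, assign each $\nu$ to a dyadic cube of side comparable to $\delta$, and note that each cube is used $O(1)$ times.

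\begin{proposition}\label{narrow}
Let $\sigma\le K^{-2}$ and $\phi\in\Phi_\sigma$. Suppose that the points $c_\nu$, $\nu\in I$, lie within $C_0/K$ of an affine subspace of dimension $j-1$. Let $G_\nu$ be Schwartz functions on $\R^N$ with Fourier support in the $K^{-2}$-neighborhood of $\{(\xi,\phi(\xi)):\xi\in\tau_\nu\}$. Then
$$\Big\|\sum_{\nu\in I}G_\nu\Big\|_p^p\lesssim_\epsilon K^{2\beta+\epsilon}\sum_{\nu\in I}\|G_\nu\|_p^p .$$
\end{proposition}

\begin{proof}
If $j=1$, then $I$ has $O(1)$ elements. So let $j\geq2$, and write the subspace as $c+V$ with $|c|\lesssim1$. With $L_V$ from Lemma \ref{proj}, define
$$\Lambda(\xi,\eta):=\Big(\pi_V(\xi-c),\ L_V\big[\eta-Q(c)-2B(c,\xi-c)\big]\Big).$$
This is an affine surjection onto $V\times\Sym(V)$ with Lipschitz constant $O(1)$.

For $\xi\in\tau_\nu$ and $\nu\in I$, write $\xi=c+v+v'$ with $v\in V$ and $v'\perp V$. Then $|v'|\lesssim K^{-1}$, and $L_VB(v,v')=0$. Since $|\phi-Q|\lesssim K^{-2}$, we get
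$$\Lambda(\xi,\phi(\xi))=\big(v,\ L_V[Q(v)+2B(v,v')+Q(v')]\big)+O(K^{-2})=(v,vv^T)+O(K^{-2}).$$
So $\Lambda$ maps the Fourier support of $G_\nu$ into a set as in Lemma \ref{dec}, with $k=j-1$, $\delta=K^{-1}$ and $v_\nu=\pi_V(c_\nu-c)$. The $c_\nu$ are $K^{-1}$-separated and lie within $C_0/K$ of $c+V$, so each ball of radius $K^{-1}$ contains $O(1)$ of the $v_\nu$.

After a modulation and a linear change of variables, neither of which affects the inequality to be proved, $\Lambda$ is a coordinate projection. Apply Lemma \ref{dec} with the remaining variables fixed, and then integrate in them. For $q=2j+2$ and $k=j-1$, we have $k(q-2)/2=j(j-1)$. Also $l(2j-1-l)\le j(j-1)$ for every integer $l$. Thus $\Gamma=2\beta$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{smoothing}]
Let $\sigma=\min\{\sigma(K),K^{-2}\}$, where $K$ will be chosen at the end. Let $R\geq K^2$, and let $\phi$ and $f$ be as in the definition of $A(R)$.

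Fix $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{\nu\in\mathbb Z^d}\psi(\xi-\nu)=1$, and put $f_\nu=\psi(KD-\nu)f$. Then $f=\sum_\nu f_\nu$, with at most $(3K)^d$ terms, and $\supp\widehat f_\nu\subset\tau_\nu$. Interpolating between $L^2$ and $L^\infty$ gives
\begin{equation}\label{orth}
\sum_\nu\|f_\nu\|_p^p\lesssim\|f\|_p^p .
\end{equation}
Write $z=(x,t)$, $F(z)=U_tf(x)$ and $F_\nu(z)=U_tf_\nu(x)$.

Tile $\R^N$ by cubes $P$ of side $K^2$, with centers $z_P=(x_P,t_P)$. Fix a Schwartz function $\vartheta$ with $|\vartheta|\geq1$ on $[-\frac12,\frac12]^N$ and with Fourier support in the unit ball. Put $\vartheta_P(z)=\vartheta((z-z_P)/K^2)$. For each $P$, define
$$s_\nu:=\sup_P|F_\nu|,\qquad s_*:=\max_\nu s_\nu,\qquad I(P):=\{\nu:s_\nu\geq K^{-d-N}s_*\}.$$
Call $P$ \emph{broad} if $I(P)$ contains a transverse tuple, and \emph{narrow} otherwise.

\emph{Broad cubes.} Let $W(y)=(1+|y|)^{-N-d-1}$ on $\R^N$. The $F_\nu$ have Fourier support in a fixed ball, so $F_\nu=F_\nu*\Theta$ for a fixed Schwartz function $\Theta$. By Cauchy--Schwarz, $s_\nu^2\lesssim_K(|F_\nu|^2*W)(z)$ for every $z\in P$. If $P$ is broad, it follows that on $P$,
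$$|F|^p\le(3K)^{dp}s_*^p\lesssim_K\sum_{(\nu_0,\dots,\nu_j)\text{ transverse}}\ \prod_{i=0}^j\big(|F_{\nu_i}|^2*W\big).$$
For $y=(x',t')$ we have $F_\nu(z-y)=U_tg(x)$, where $g=(U_{-t'}f_\nu)(\cdot-x')$. This $g$ has Fourier support in $\tau_\nu$. By \eqref{fixed} it satisfies $\|g\|_p^2\lesssim(1+|y|)^d\|f\|_p^2$. Since $(1+|y|)^dW(y)$ is integrable, Proposition \ref{broad} gives
\begin{equation}\label{bsum}
\sum_{P\text{ broad}}\int_P|F|^p\omega_R\lesssim_KR^\beta\|f\|_p^p .
\end{equation}

\emph{Narrow cubes.} If $P$ is narrow, then by Lemma \ref{greedy} we may apply Proposition \ref{narrow} to the functions $\vartheta_PF_\nu$ with $\nu\in I(P)$. The other indices satisfy
$$\int_P\Big|\sum_{\nu\notin I(P)}F_\nu\Big|^p\lesssim K^{2N}(K^{-N}s_*)^p\le s_*^p\lesssim\sum_\nu\|\vartheta_PF_\nu\|_p^p,$$
where the last step is Bernstein's inequality. Hence
$$\int_P|F|^p\lesssim_\epsilon K^{2\beta+\epsilon}\sum_\nu\|\vartheta_PF_\nu\|_p^p .$$
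Because $R\geq K^2$, we have $\omega_R(t)\lesssim\omega_R(t_P)$ on $P$, and $\sum_P\omega_R(t_P)|\vartheta_P(x,t)|^p\lesssim\omega_R(t)$. Both constants are independent of $K$. Therefore
\begin{equation}\label{nsum}
\sum_{P\text{ narrow}}\int_P|F|^p\omega_R\lesssim_\epsilon K^{2\beta+\epsilon}\sum_\nu\int\|U_tf_\nu\|_p^p\,\omega_R(t)\,\dd t .
\end{equation}

\emph{Rescaling.} Write $f_\nu(x)=e(c_\nu\cdot x)g(x/K)$, so that $\supp\widehat g\subset[-1,1]^d$, and put
$$\phi_\nu(\xi)=K^2\big[\phi(c_\nu+\xi/K)-\phi(c_\nu)-\nabla\phi(c_\nu)\xi/K\big].$$
This operation fixes $Q$ and does not increase the size of derivatives of order at least two. So $\phi_\nu\in\Phi_\sigma$. Moreover,
$$|U_t^\phi f_\nu(x)|=\big|U^{\phi_\nu}_{t/K^2}g\big(K^{-1}(x+\nabla\phi(c_\nu)^Tt)\big)\big|.$$
Hence the $\nu$th integral in \eqref{nsum} is at most $A(R/K^2)\|f_\nu\|_p^p$. Combining this with \eqref{orth} and \eqref{bsum}, we obtain
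$$A(R)\le C_KR^\beta+C_\epsilon K^{2\beta+\epsilon}A(R/K^2),\qquad R\geq K^2,$$
where $C_\epsilon$ does not depend on $K$.

Choose $K$ so that $C_\epsilon\le K^\epsilon/2$. Then $\widetilde A(R):=R^{-\beta-\epsilon}A(R)$ satisfies $\widetilde A(R)\le C_K+\frac12\widetilde A(R/K^2)$. It is bounded on $[1,K^2]$, and therefore on $[1,\infty)$.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{general}}\label{s4}

We use the following observation twice. Suppose that a smooth function of $(\xi,w)$ is comparable to $|w|^2$ near the origin. By Taylor's formula, it equals $\langle G(\xi,w)w,w\rangle$ near the origin, with $G$ smooth and positive definite.

\subsection{Sufficiency}

Let $\alpha^*(p)$ denote the threshold in Theorem \ref{general}. Fix $p$, fix $\alpha>\alpha^*(p)$, and take $0<\epsilon<\alpha-\alpha^*(p)$. The multiplier is smooth away from $S$. By a partition of unity, it suffices to treat a small neighborhood of each point $z_0\in S$.

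In orthonormal coordinates $(\xi,\eta)$ centered at $z_0$, the manifold is the graph of $\phi_0=Q+O(|\xi|^3)$, where $Q$ comes from a $j$-free map. Choose $\sigma$ so that Theorem \ref{smoothing} holds for this $Q$ and $\epsilon$, with each of $1,\dots,j$ in place of $j$. For small $\ell$, the map $\phi=\ell^{-2}\phi_0(\ell\,\cdot)$ lies in $\Phi_\sigma$. Since $\M_p$ is invariant under affine maps, we are reduced to a multiplier
\begin{equation}\label{model}
m(\xi,\eta)=a(\xi,w)\langle G(\xi,w)w,w\rangle^{\alpha/2},\qquad w=\eta-\phi(\xi),
\end{equation}
where $a$ is smooth and compactly supported in $(-\frac12,\frac12)^d\times\{|w|<1\}$.

Decomposing dyadically in $|w|$, we write
$$m=\sum_{R=1,2,4,\dots}R^{-\alpha}a_R(\xi,Rw).$$
The functions $a_R$ are supported in a fixed compact set, and each of their derivatives is bounded uniformly in $R$. Let $T_R$ be the operator with multiplier $a_R(\xi,Rw)$. Put $b_v(\xi)=\int a_R(\xi,u)e(u\cdot v)\,\dd u$, and fix $\rho_0\in C_c^\infty((-1,1)^d)$ equal to $1$ on $[-\frac12,\frac12]^d$. For Schwartz $F$,
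$$T_RF(\cdot,t)=R^{-n}\int b_{(t-s)/R}(D)\,U_{t-s}\,\rho_0(D)F(\cdot,s)\,\dd s .$$
The kernel of $b_v(D)$ has $L^1$ norm $O_E((1+|v|)^{-E})$ for every $E$.

Let $q=2i+2$ with $1\le i\le j$, and let $\omega_R$ be the corresponding weight. The inequalities of Minkowski and H\"older, followed by Theorem \ref{smoothing}, give
\begin{equation}\label{TR}
\|T_RF\|_q^q\lesssim\iint\omega_R(t-s)\|U_{t-s}\rho_0(D)F(\cdot,s)\|_q^q\,\dd t\,\dd s\lesssim R^{\frac{i(i-1)}2+\epsilon}\|F\|_q^q .
\end{equation}
Also $\|T_R\|_{2\to2}\lesssim1$ by Plancherel's theorem, and $\|T_R\|_{\infty\to\infty}\lesssim R^{d/2}$ by \eqref{fixed}.

We have $\alpha^*(2i+2)=\frac{i(i-1)}{2(2i+2)}$ for $0\le i\le j$, and $\alpha^*(\infty)=d/2$. Between consecutive exponents in this list, $\alpha^*$ is affine in $1/p$. The Riesz--Thorin theorem therefore gives $\|T_R\|_{p\to p}\lesssim R^{\alpha^*(p)+\epsilon}$, and the sum over $R$ converges. This proves Theorem \ref{general}. Since $d+r_d=d(d+3)/2$, it also proves the sufficiency in Theorem \ref{main}.

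\subsection{Necessity}

The necessary conditions come from testing the kernel on affine sections.

\begin{lemma}\label{section}
Let $z_0\in S$ with $\chi(z_0)\neq0$. Let $\Pi$ be an affine subspace through $z_0$, with affine coordinates $(\xi,\eta)\in\R^k\times\R^{n'}$ centered at $z_0$, where $k,n'\geq1$. Suppose that on $\Pi$, near $z_0$,
$$\dist((\xi,\eta),S)\sim|\eta-\phi(\xi)|$$
for a smooth map $\phi$, and that $t_0\cdot D^2\phi(0)$ is nonsingular for some $t_0\in\R^{n'}$. If $\alpha>0$ is not an even integer, $2\le p\le\infty$ and $m^\alpha\in\M_p$, then
$$\alpha>\frac k2-\frac{k+n'}p .$$
\end{lemma}

\begin{proof}
By de Leeuw's theorem \cite{dL}, the restriction of a continuous $L^p$ multiplier to an affine subspace is an $L^p$ multiplier. Restrict $m^\alpha$ to $\Pi$ and multiply by a cutoff with small support. We obtain $m\in\M_p=\M_{p'}$ of the form \eqref{model}, with $a(0,0)\neq0$. Since $m$ has compact support, its kernel $\mathcal K$ lies in $L^{p'}$. We have
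$$\mathcal K(x,t)=\int e(x\cdot\xi+t\cdot\phi(\xi))\,b(\xi,t)\,\dd\xi,\qquad b(\xi,t)=\int a\,\langle Gw,w\rangle^{\alpha/2}e(t\cdot w)\,\dd w .$$
A dyadic decomposition in $|w|$ and integration by parts show that $|\partial_\xi^\gamma b(\xi,t)|\lesssim_\gamma|t|^{-n'-\alpha}$.

Put $G_0=G(\xi,0)$. Near $w=0$, replacing $a$ and $G$ by their values at $w=0$ produces an error whose $w$-derivatives of order $l$ are $O(|w|^{\alpha+1-l})$. The same dyadic argument, with the formula for the Fourier transform of $|w|^\alpha$, then gives for large $|t|$
\begin{equation}\label{symbol}
b(\xi,t)=c\,a(\xi,0)(\det G_0)^{-1/2}\langle G_0^{-1}t,t\rangle^{-\frac{n'+\alpha}2}+O(|t|^{-n'-\alpha-1}).
\end{equation}
Here $c$ is a nonzero multiple of $1/\Gamma(-\alpha/2)$, so $c\neq0$.

Let $t$ be large and lie in a narrow open cone around $t_0$. Plancherel's theorem and stationary phase give
$$\|\mathcal K(\cdot,t)\|_2\gtrsim|t|^{-n'-\alpha},\qquad\|\mathcal K(\cdot,t)\|_\infty\lesssim|t|^{-n'-\alpha-k/2}.$$
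Since $p'\le2$,
$$\|\mathcal K(\cdot,t)\|_{p'}^{p'}\geq\|\mathcal K(\cdot,t)\|_2^2\,\|\mathcal K(\cdot,t)\|_\infty^{p'-2}\gtrsim|t|^{k-p'(n'+\alpha+k/2)} .$$
Integrability over the cone forces $p'(n'+\alpha+k/2)>k+n'$, which is the claim.
\end{proof}

We now finish the proof of Theorem \ref{main}. In Case (2) the second fundamental form is a bijection, so some normal component of it is positive definite. Lemma \ref{section} with $\Pi=\R^N$ gives $\alpha>\frac d2-\frac{d(d+3)}{2p}$. This is \eqref{cond} when $p\geq2d+2$.

In Case (1), the geometric hypotheses of Lemma \ref{section} are invariant under affine maps, and the affine symmetries of $S$ act transitively. So we may verify them at one point. For $\mathcal V_d$ we use the origin. For $\mathcal P_d$ we use $e_0e_0^T$, and write a matrix of trace one as
$$\begin{pmatrix}1-\operatorname{tr}\eta&\xi^T\\ \xi&\eta\end{pmatrix}.$$
In both cases $S$ is locally the graph $\eta=\mu(\xi)\xi\xi^T$, where $\mu$ is a smooth scalar function with $\mu(0)=1$. For $\mathcal P_d$ one has $\mu(\xi)=2/(1+\sqrt{1-4|\xi|^2})$, which also confirms that $\mathcal P_d$ is free.

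For $1\le k\le d$, take $\Pi=\R^k\times\Sym_k$, with $\Sym_k$ embedded as the upper left block. On $\Pi$ the distance to $S$ is comparable to $|\eta-\mu(\xi)\xi\xi^T|$, and we can take $t_0$ to be the identity matrix. Lemma \ref{section} gives
$$\alpha>\frac k2-\frac{k(k+3)}{2p}=\frac{k(p-k-3)}{2p}.$$
Together with $\alpha>0$, these conditions are \eqref{cond}. \qed

\section{Further applications and remarks}\label{s5}

First, consider $j=1$. A map $B$ is $1$-free exactly when it is nonsingular, meaning that $B(v,w)\neq0$ for all nonzero $v$ and $w$. Harrison calls the corresponding immersions semifree. He showed that they are open and dense among the smooth maps of a $d$-manifold into $\R^{4d-1}$ \cite[Theorem 2.6]{Har}. So the next theorem applies to generic compact $d$-dimensional submanifolds of $\R^{4d-1}$.

\begin{theorem}
Let $S$ be $1$-free and $1\le p\le\infty$. Then $m^\alpha\in\M_p$ for every $\alpha>0$ if and only if $4/3\le p\le4$.
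\end{theorem}

\begin{proof}
Sufficiency follows from Theorem \ref{general} and duality. For the converse, let $p\geq2$ and $0<\alpha<1$, and suppose that $m^\alpha\in\M_p$. Use orthonormal coordinates as in Section \ref{s4} at a point of $S$ where $\chi\neq0$. Take a unit vector $v$, and put $u=Q(v)\neq0$. As $\ell\to0$, uniformly on compact subsets of $\R^2$,
$$D_\ell(s,y):=\ell^{-2}\dist\big((\ell sv,\ell^2yu),S\big)=D_0(s,y)+O(\ell),\qquad D_0(s,y):=|u|\,|y-s^2| .$$
Let $\zeta\in C_c^\infty(\R^2)$ equal $1$ near the origin, and let $\mathcal K_\ell$ be the inverse Fourier transform of $\zeta D_\ell^\alpha$. By de Leeuw's theorem and affine invariance, $\|\mathcal K_\ell\|_{p'}\lesssim\ell^{-2\alpha}$ for small $\ell>0$.

We have $|D_\ell^\alpha-D_0^\alpha|\le|D_\ell-D_0|D_0^{\alpha-1}$, and $D_0^{\alpha-1}$ is locally integrable. So $\|\mathcal K_\ell-\mathcal K_0\|_\infty\lesssim\ell$. By \eqref{symbol} and stationary phase, $|\mathcal K_0(x,t)|\gtrsim t^{-3/2-\alpha}$ for large $t$ and $|x|\le ct$.

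Take $R=c'\ell^{-1/(3/2+\alpha)}$ with $c'$ small. Then $|\mathcal K_\ell|\gtrsim R^{-3/2-\alpha}$ on a set of area comparable to $R^2$. Thus $R^{2/p'-3/2-\alpha}\lesssim R^{\alpha(3+2\alpha)}$, and letting $\ell\to0$ gives
$$\frac12-\frac2p\le4\alpha+2\alpha^2 .$$
If this holds for all small $\alpha$, then $p\le4$.
\end{proof}

Second, Theorem \ref{general} is sharp for large $p$ in two more families, in both of which $n=r_j$. The first contains all holomorphic curves $\{(z,h(z))\}\subset\mathbb C^2$ with $h''$ nowhere zero. The second is the graph of a basis of the harmonic quadratic forms.

\begin{theorem}
Let $2\le p\le\infty$, and let $\alpha>0$ not be an even integer.

\noindent{\rm(1)} If $S$ is a $1$-free surface in $\R^4$, then \eqref{aim} holds if and only if $\alpha>\max\{0,1-\frac4p\}$.

\noindent{\rm(2)} Let $d\geq2$, and let $S$ be the graph of $Q(\xi)=\xi\xi^T-\frac{|\xi|^2}dI$, with values in the traceless symmetric matrices, so that $N=\frac{d(d+3)}2-1$. Then \eqref{aim} holds if and only if
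$$\alpha>\max\Big\{\alpha_{d-1}(p),\ \frac d2-\frac Np\Big\}.$$
\end{theorem}

\begin{proof}
(1) Sufficiency is Theorem \ref{general} with $j=1$ and $r_1=2$. For $v\neq0$ the map $B(v,\cdot):\R^2\to\R^2$ is onto. So $t_0\cdot B$ is nonsingular for every $t_0\neq0$, and Lemma \ref{section} applies with $\Pi=\R^4$.

(2) The kernel of $B$ is $\R I$. Every element of $V\odot\R^d$ vanishes as a quadratic form on $V^\perp$. Hence $B$ is $(d-1)$-free, and $r_{d-1}=n$. Since $\alpha_d(p)=\alpha_{d-1}(p)$ for $p\le2d$, Theorem \ref{general} gives sufficiency.

For necessity, the affine symmetries of $S$ again allow us to work at the origin. Apply Lemma \ref{section} with $\Pi=\R^k\times B(\Sym(\R^k))$ for $1\le k\le d-1$. These sections are affine copies of $\mathcal V_k$. Then apply it with $\Pi=\R^N$ and $t_0=\operatorname{diag}(1,\dots,1,1-d)$.
\end{proof}

Third, we obtain a sharp local smoothing estimate for the Schr\"odinger equation with matrix-valued time.

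\begin{theorem}
Let $2\le p<\infty$. The estimate
$$\Big(\int_{\{t\in\Sym_d:\,|t|\le1\}}\big\|e^{2\pi i\langle tD,D\rangle}f\big\|_{L^p(\R^d)}^p\,\dd t\Big)^{1/p}\lesssim\|f\|_{W^{s,p}(\R^d)}$$
holds if $s>2\alpha_d(p)$, and fails if $0\le s<2\alpha_d(p)$.
\end{theorem}

\begin{proof}
Take $\phi(\xi)=Q(\xi)=\xi\xi^T$, which lies in $\Phi_\sigma$ for every $\sigma$. Interpolating Theorem \ref{smoothing} as in Section \ref{s4}, we get
$$\Big(R^{-n}\int_{|t|\le R}\|U_t\rho_0(D)f\|_p^p\,\dd t\Big)^{1/p}\lesssim_\epsilon R^{\alpha_d(p)+\epsilon}\|f\|_p .$$
Rescale this with $R$ comparable to $4^l$, and sum over the Littlewood--Paley pieces of frequency $2^l$. This proves the estimate for $s>2\alpha_d(p)$.

Conversely, suppose that the estimate holds for some $s\geq0$. After rescaling, it gives the last display with $R^{s/2}$ on the right. The argument leading to \eqref{TR} then gives \eqref{aim} for $\mathcal V_d$, with $\chi$ supported near the origin, for all $\alpha>s/2$. By Theorem \ref{main}, $s\geq2\alpha_d(p)$.
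\end{proof}

Finally, we state the limits of these results. Theorem \ref{main} gives the best bound that holds for all free submanifolds. It does not identify the index of each individual free submanifold when $4<p<2d+2$. The lower bounds in that range use affine sections that a perturbation may destroy, so the index may depend on derivatives of order three and higher. Our argument also needs the rank in Lemma \ref{rank} to be maximal for every independent tuple. This fails for $(\xi_1^2,\xi_2^2)$, so curved perturbations of a product of two parabolas are not covered.

\end{document}
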